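\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\SL}{\mathrm{SL}_2(\RR)}
\newcommand{\supp}{\mathop{\mathrm{supp}}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{\bf Remark}

\begin{document}

\title{\bf Quantum percolation on random trees\\ below the Harris threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider the adjacency operator of the Galton--Watson tree
with Poisson offspring of mean $c$, the local limit of sparse
Erd\H{o}s--R\'enyi graphs. We prove that for every $c\ge1.41$ it has
absolutely continuous spectrum, almost surely when the tree is infinite.
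The quantum percolation threshold is therefore strictly smaller than
both values proposed for it, Harris's $1.4215\ldots$ and $e$. The same
method shows that the Anderson--Bernoulli model on a tree with branching
number at least five has absolutely continuous spectrum at every disorder.
\end{abstract}

\section{Introduction}

A quantum particle on a percolation cluster may fail to propagate even
when the cluster is infinite, because its wave is scattered by the
irregular geometry. The quantum percolation problem, which goes back to
de~Gennes, Lafore and Millot \cite{GLM}, asks from which density on
propagation takes place. In spectral terms, one looks for the onset of
absolutely continuous spectrum of the adjacency operator.

The basic mean-field example is the Galton--Watson tree with Poisson
offspring of mean $c$, which can be infinite as soon as $c>1$. Harris
\cite{Ha1,Ha2} proposed an exact formula for the quantum threshold on
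regular trees. In the Poisson limit it gives the root of
\[
  2c\log c=1,\qquad c_H=1.42152\ldots,
\]
and the numerical work \cite{EE} supported this value. Bauer and
Golinelli \cite{BG} recovered $c_H$ from an analysis of the kernel, and
found another singularity of the spectrum at $c=e$.

On the rigorous side, the averaged spectral measure has a continuous
part for all $c>1$ \cite{BSV}, and extended states at the single energy
zero emerge at $c=e$ \cite{CS}. Absolutely continuous spectrum was
obtained in \cite{Ke,Bo} for random trees close to a deterministic one.
Arras and Bordenave \cite{AB} established it for the Poisson tree when
$c$ exceeds a large unspecified constant. They raised the question of the
optimal constant and named $e$ and $c_H$ as the candidates. In the
opposite direction, Becker and Oltman \cite{BO} recently proved that on
regular trees there is no absolutely continuous spectrum just above the
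classical threshold. For random potentials on regular trees, the weak
disorder regime is well understood \cite{Kl,AB,DS,JL}. Beyond it one has
the resonant delocalization criterion of Aizenman and Warzel \cite{AW},
which requires a potential with a regular density and so applies neither
to percolation nor to Bernoulli potentials.

In this paper we show that both candidates are wrong: the Poisson tree
has absolutely continuous spectrum for all $c\ge1.41$. We also obtain
absolutely continuous spectrum for the Anderson--Bernoulli model at
arbitrarily strong disorder.

Our first step resembles the method by which Klopp and Pankrashkin \cite{KP}
treated quantum graphs with random edge lengths, another model whose
disorder is purely geometric. They solve the eigenvalue equation on the
random pieces of the graph. This leaves an energy-dependent discrete
operator on a fixed vertex set, in which the geometry appears through
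Weyl functions, and the estimates come from averaging these functions.
We do the same with the branches attached to a path in the tree. In
\cite{KP} the averaging is provided by the density of the lengths. Here
the randomness is discrete, and we derive a density from the
self-similarity of the tree, using a theorem of Li \cite{Li} on
Furstenberg measures. (High-frequency smoothing was used for a similar
purpose by Bourgain \cite{Bou} in dimension one.) This makes the
resonance mechanism of \cite{AW} available. The resulting criterion is
then verified by step-by-step sum rules of Killip--Simon type
\cite{KS,NPVY}; sum rules on trees appear earlier in \cite{De}. Passing
below $c_H$ takes a sum rule of order ten together with a change of the
law of the tree near the path.

\section{Percolation models on a Galton--Watson tree}

Let $N$ be a random variable with values in $\{0,1,2,\dots\}$ and mean
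$m\in(1,\infty)$, and let $T$ be the Galton--Watson tree with root $o$ and
offspring distributed as $N$. For a vertex $v$ we denote by $|v|$ its
generation, by $N_v$ the number of its children, and by $T_v$ the subtree
formed by $v$ and its descendants. We say that $T$ \emph{survives} if it
is infinite. The extinction probability is $q<1$.

Let $(V_v)$ be bounded, independent, identically distributed real random
variables, independent of $T$. We study the operator
\[
  (H\psi)(v)=\sum_{w\sim v}\psi(w)+V_v\psi(v)
\]
in $\ell^2(T)$. It is almost surely essentially self-adjoint on finitely
supported functions \cite[Proposition 7]{BLS}. Quantum percolation is the
case $V\equiv0$.

Let $H_v$ be the corresponding operator on $T_v$, and put
$Z_v(z)=\langle\delta_v,(H_v-z)^{-1}\delta_v\rangle$ for $\Im z>0$. These
functions satisfy the standard recursion
\begin{equation}\label{eq-rec}
  Z_v=-\Big(z-V_v+\sum_{w\text{ child of }v}Z_w\Big)^{-1}.
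\end{equation}
We recall that the Borel transform $F$ of a positive measure of mass at
most one has finite boundary values almost everywhere, and that
\begin{equation}\label{eq-weak}
  \mathrm{Leb}\{E:\,|F(E+i0)|>\lambda\}\le C/\lambda
\end{equation}
with an absolute constant $C$. By Fubini's theorem, for almost every
$E\in\RR$ the limits $Z_v(E):=Z_v(E+i0)$ almost surely exist, are finite
and non-zero, and obey \eqref{eq-rec}; moreover
$\EE|Z_o(E)|^{1/2}<\infty$. Only such energies are considered below.

By \eqref{eq-rec}, $Z_o(E)$ is real if and only if $Z_w(E)$ is real for
all children $w$ of $o$. Hence $\PP\{Z_o(E)\in\RR\}$ is a fixed point of
the generating function of $N$, and it equals $q$ or $1$. Define the
non-random set
\[
  \cA:=\big\{E:\ \PP\{\Im Z_o(E)>0\}>0\big\}.
\]
Finite trees have real boundary values. Therefore, almost surely on
survival, the density $\pi^{-1}\Im Z_o$ of the absolutely continuous part
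of the spectral measure at the root is positive almost everywhere on
$\cA$, and it vanishes almost everywhere outside $\cA$. Thus $H$ has
absolutely continuous spectrum, almost surely on survival, whenever $\cA$
has positive Lebesgue measure. Our main result is

\begin{theorem}\label{th1}
Let $V\equiv0$ and $c\ge1.41$.

\noindent\textup{(a)} If $N$ is Poisson with mean $c$, then $\cA$ has
positive Lebesgue measure. In particular, the quantum percolation
threshold of the Poisson tree is strictly smaller than $c_H$.

\noindent\textup{(b)} The same conclusion on $\cA$ holds if $N$ is
binomial with parameters $K$ and $c/K$, for all $K\ge K_0(c)$.
\end{theorem}

The method also applies to singular potentials.

\begin{theorem}\label{th2}
Let $N\equiv K\ge2$, and assume that the law of $V_o$ has an atom of mass
$p>K^{-1/2}$. Then $\cA$ has positive Lebesgue measure. In particular,
for $K\ge5$ this holds for every potential taking two values, whatever
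these values and their probabilities.
\end{theorem}

\begin{rem}
Cutting an edge is a perturbation of rank two and does not affect the
absolutely continuous spectrum. Hence theorem~\ref{th1}(b) and
theorem~\ref{th2} carry over to bond percolation and to the Anderson
model on the $(K+1)$-regular tree. As the threshold of Harris for that
tree is asymptotic to $c_H/K$, it is too large for all large $K$.

We do not determine the true threshold, and we have no reason to believe
that $1.41$ is optimal. Nor do we contradict the analysis of the kernel
in \cite{BG}. What fails is the identification of that zero-energy
transition with the onset of absolutely continuous spectrum.
\end{rem}

\section{Resonances and reduced operators}

Let $|x|=n\ge1$, and let $o=x_0,x_1,\dots,x_n=x$ be the path from the
root to $x$. For $0\le j<n$, the children of $x_j$ other than $x_{j+1}$
are called \emph{side children}. If $w$ is one of them, a square summable
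solution of $(H-z)\psi=0$ on $T_w$ satisfies $\psi(w)=-Z_w\psi(x_j)$.
Eliminating the side branches in this way reduces $z-H$ on
$T\setminus T_x$ to the $n\times n$ Jacobi matrix $M_x(z)$ with
off-diagonal entries $-1$ and diagonal entries
\[
  a_j(z)=z-V_{x_j}+\sum_{w\text{ side child of }x_j}Z_w(z),
  \qquad 0\le j<n .
\]
It plays the role of the operator $M_\Lambda(l^\omega,E)$ of \cite{KP}.
Put $D_x:=\det M_x$. Then $1/D_x$ is the corner entry of $M_x^{-1}$,
that is, the transmission amplitude along the path. One has
\begin{equation}\label{eq-fact}
  D_x=r_0r_1\cdots r_{n-1},\qquad r_{n-1}=a_{n-1},\quad
  r_j=a_j-1/r_{j+1}.
\end{equation}
Here $-1/r_j$ is the Green function at $x_j$ of the tree
$T_{x_j}\setminus T_x$. Consequently
\begin{equation}\label{eq-rj}
  r_j(z)=z-V_{x_j}+\int\frac{d\rho_j(s)}{s-z},
\end{equation}
where $\rho_j$ is a positive measure of mass at most $N_{x_j}$, all of
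whose moments are finite.

Sums over a generation are computed by size-biasing, see \cite{LPP}. Let
$\PP\{\hat N=k\}=k\,\PP\{N=k\}/m$. Denote by $\PP_*$ the law of a path
$x_0,\dots,x_{n-1}$ whose vertices have independent numbers $\hat N-1$ of
side children, each carrying an independent copy of $T$. The potentials
keep their law. For $F,G\ge0$,
\begin{equation}\label{eq-many}
  \EE\sum_{|x|=n}F(T\setminus T_x,x)\,G(T_x)=m^n\,\EE_*[F]\;\EE[G(T)].
\end{equation}

The heuristics of \cite{AW} is that absolutely continuous spectrum
appears when the sum of the transmission amplitudes over a generation
grows. We use an energy-averaged form of this sum. For a compactly
supported probability measure $\sigma$ with a bounded density, set
\[
  \Phi(\sigma):=\limsup_{n\to\infty}\frac1n\log\EE\sum_{|x|=n}
  \exp\Big(-\int\log|D_x(E)|\,d\sigma(E)\Big).
\]
Theorems \ref{th1} and \ref{th2} follow at once from the next two
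estimates. In theorem~\ref{th2} we shift the energy so that the atom is
at $0$.

\begin{theorem}[The resonance estimate]\label{th-res}
Assume that $\PP\{V_o=0\}>0$, and that
$\supp\sigma\subset[-2\sqrt K,2\sqrt K]$ for some $K$ with
$\PP\{N=K\}>0$. Then
\[
  \Phi(\sigma)\le\sigma(\cA)\,\log m .
\]
\end{theorem}

\begin{theorem}[The transmission estimate]\label{th-tr}
In each of the situations of theorems \ref{th1} and \ref{th2} there is a
measure $\sigma$ as in theorem~\ref{th-res} with $\Phi(\sigma)>0$.
\end{theorem}

\section{Proof of theorem \ref{th-res} (resonance estimate)}

Introduce the transfer matrices of $M_x$,
\[
  g(a)=\begin{pmatrix}0&-1\\1&a\end{pmatrix},\qquad
  U_x=g(a_0)\cdots g(a_{n-1}).
\]
The matrix $g(a)$ acts on the projective line by
$\zeta\mapsto-1/(a+\zeta)$, so \eqref{eq-rec} reads $Z_o=U_x\cdot Z_x$.
Put
\[
  \Lambda_n(E):=\EE\sum_{|x|=n}\|U_x(E)\|^{-1}.
\]
Since $\det U_x=1$, we have $\Lambda_n\le m^n$. The main point is that
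\begin{equation}\label{eq-claim}
  \sup_n\Lambda_n(E)<\infty\quad\text{for almost every }
  E\in(-2\sqrt K,2\sqrt K)\setminus\cA .
\end{equation}

\medskip\noindent\emph{Step 1: \eqref{eq-claim} implies the theorem.}
Write $U_x=\big(\begin{smallmatrix}\alpha&\beta\\
\gamma&\delta\end{smallmatrix}\big)$, so that $\delta=D_x$. The functions
\begin{gather*}
  F_1=\beta/\delta=g(a_0)\cdots g(a_{n-1})\cdot0,\qquad
  F_2=\alpha/\gamma=g(a_0)\cdots g(a_{n-2})\cdot0,\\
  F_3=-\gamma/\delta=g(a_{n-1})\cdots g(a_0)\cdot0
\end{gather*}
satisfy $\Im F_i\ge0$ and $|F_i|\le1/\Im z$, because $\Im a_j\ge\Im z$.
They are therefore Borel transforms of measures of mass at most one. As
$\|U_x\|\le|D_x|\prod_i(1+|F_i|)$, the bound \eqref{eq-weak} gives
\[
  \int\log\|U_x\|\,d\sigma\le\int\log|D_x|\,d\sigma+C_\sigma ,
\]
where $C_\sigma$ depends only on $\sigma$. Let
$\tilde\Lambda_n=\max(\Lambda_n,1)$. By Jensen's inequality,
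\[
  \exp\Big(-\int\log\|U_x\|\,d\sigma\Big)\le
  \exp\Big(\int\log\tilde\Lambda_n\,d\sigma\Big)
  \int\frac{\|U_x\|^{-1}}{\tilde\Lambda_n}\,d\sigma .
\]
After summation over $x$ and expectation, the last integral contributes
at most $1$. Hence
$\Phi(\sigma)\le\limsup_n\int n^{-1}\log\tilde\Lambda_n\,d\sigma$. The
integrand lies in $[0,\log m]$, and by \eqref{eq-claim} it tends to zero
$\sigma$-almost everywhere outside $\cA$. The theorem follows.

\medskip
It remains to prove \eqref{eq-claim}. Fix $E=2\sqrt K\cos\vartheta$
outside $\cA$, with $\vartheta/\pi$ irrational; this last condition
excludes countably many energies. All the $Z_v(E)$ are almost surely
real. Let $\nu$ be the law of $Z_o(E)$ conditioned on survival.

\medskip\noindent\emph{Step 2: $\nu$ has full support.}
Let $X$ be the support of $\nu$ in $\RR\cup\{\infty\}$, and let
$\zeta\in X\cap\RR$. With positive probability $V_o=0$ and the root has
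exactly $K$ children, all with infinite subtrees and with $Z_w(E)$
arbitrarily close to $\zeta$. Hence $X$ contains
$\varphi(\zeta):=-1/(E+K\zeta)$. As $\nu(\{\infty\})=0$, the set
$X\cap\RR$ is dense in $X$, so $\varphi(X)\subset X$. The M\"obius map
$\varphi$ is conjugate to the rotation of the circle by $2\vartheta$.
All its forward orbits are dense, and therefore $X=\RR\cup\{\infty\}$.

\medskip\noindent\emph{Step 3: Lebesgue measure is absolutely continuous
with respect to $\nu$.} We use the following special case of
\cite[Theorem 1.5 in the arXiv version]{Li}. Let $\lambda$ be a
probability measure on $\SL$ whose support generates a Zariski dense
subgroup, and such that $\int\|g\|^\epsilon d\lambda<\infty$ for some
$\epsilon>0$. Let $\nu$ be its stationary measure on $\RR\cup\{\infty\}$.
Then there is $\varepsilon>0$ such that for every
$\chi\in C_c^\infty(\RR)$,
\begin{equation}\label{eq-li}
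  \Big|\int e^{i\xi\zeta}\chi(\zeta)\,d\nu(\zeta)\Big|
  \le C_\chi(1+|\xi|)^{-\varepsilon},\qquad\xi\in\RR .
\end{equation}

Condition on survival, and let $w_1$ be the first child of $o$ with an
infinite subtree. Given which children have infinite subtrees, the
subtrees are independent. Thus $Z_o=g(a)\cdot Z_{w_1}$, where $Z_{w_1}$
has law $\nu$ and is independent of
$a=E-V_o+\sum_{w\ne w_1}Z_w$. So $\nu$ is stationary for the law of
$g(a)$. The variable $|a|^{1/2}$ is integrable, because $m<\infty$ and
$\EE|Z_o(E)|^{1/2}<\infty$.

With positive probability a second child has an infinite subtree. Hence
the law of $a$ dominates $\kappa\,\nu*\varpi$ for some $\kappa>0$ and
some probability measure $\varpi$ on $\RR$, and
\begin{equation}\label{eq-dom}
  \nu\ge\kappa\,\iota_*(\nu*\nu*\varpi),\qquad\iota(\zeta):=-1/\zeta .
\end{equation}
By step 2 the support of $a$ is $\RR$. The matrices $g(a)^{-1}g(a')$ and
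$g(a')g(a)^{-1}$ exhaust the upper and the lower unipotent matrices,
which generate $\SL$. So \eqref{eq-li} holds for our $\nu$.

Fix $0\le\chi\le1$ with $\nu_1:=\chi\nu\ne0$, and let $\varpi_1\ne0$ be
the restriction of $\varpi$ to a compact set. Call $s\in\RR$
\emph{admissible} if some non-zero compactly supported measure $\rho$
with $0\le\rho\le C\nu$ belongs to the Sobolev space $H^s(\RR)$. The
choice $\rho=\nu_1$ shows that $-1$ is admissible.

Let $s$ be admissible, with measure $\rho$. By \eqref{eq-li}, the measure
$\rho*\nu_1*\varpi_1$ lies in $H^{s+\varepsilon}$. Its Fourier transform
tends to zero, so it is not concentrated at $0$. Choose
$\chi'\in C_c^\infty(\RR\setminus\{0\})$, $0\le\chi'\le1$, such that
\[
  \rho':=\iota_*\big(\chi'\cdot(\rho*\nu_1*\varpi_1)\big)\ne0 .
\]
Smooth cut-offs and diffeomorphisms preserve compactly supported elements
of a Sobolev space, so $\rho'\in H^{s+\varepsilon}$. By \eqref{eq-dom},
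$\rho'\le C'\nu$. Thus $s+\varepsilon$ is admissible.

After finitely many steps we reach $s>1/2$, where $\rho$ has a continuous
density. Hence $\nu$ dominates a positive multiple of Lebesgue measure on
some interval. Since $\nu*\varpi$ has full support, $\nu*\nu*\varpi$
dominates a measure with an everywhere positive density. The claim now
follows from \eqref{eq-dom}.

\medskip\noindent\emph{Step 4: counting resonant paths.}
Let $\mu$ be $m$ times the law of $g(a_0(E))$ under $\PP_*$. By
\eqref{eq-many}, $\EE\sum_{|x|=n}F(U_x(E))=\int F\,d\mu^{*n}$. With
positive probability $x_0$ has a side child with an infinite subtree. So
by step 3, Lebesgue measure is absolutely continuous with respect to the
law of $a_0(E)$. Now
\[
  g(a)g(a')g(a'')=\begin{pmatrix}-a'&1-a'a''\\aa'-1&*\end{pmatrix},
\]
and this formula defines a diffeomorphism from $\{a'\ne0\}\subset\RR^3$
onto an open subset of $\SL$ of full Haar measure. Hence $\mu^{*3}$
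dominates a bounded, integrable, almost everywhere positive density. The
convolution square of such a density is continuous and positive
everywhere. So $\mu^{*6}$ dominates a positive multiple of Haar measure
on $\{\|g\|\le10\}$.

It follows that for every unit vector $e\in\RR^2$, the image of
$\mu^{*6}$ under $g\mapsto ge$ dominates a fixed positive multiple of
Lebesgue measure on the annulus $\{1/8<\|u\|<1/4\}$. The multiple does
not depend on $e$, by rotation invariance.

Let $U\in\SL$. If $u$ lies in this annulus and makes an angle at most
$1/\|U\|$ with the direction most contracted by $U$, then
$\|Uu\|\le2\|u\|<1/2$. These $u$ fill an area of at least
$\mathrm{const}/\|U\|$. Consequently there is $\kappa'>0$ such that
\[
  \EE\,\#\{x:\ |x|=n+6,\ \|U_x(E)e\|<1/2\}\ge\kappa'\Lambda_n(E)
  \quad\text{for all $n$ and $e$.}
\]

Suppose now that $\Lambda_n(E)$ is unbounded. Fix a generation $n$ in
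which the expected number of $x$ with $\|U_x(E)e\|<1/2$ is at least $4$
for all $e$. For $B>1$ let $\cG_x$ be the event that
\[
  N_{x_j}\le B\quad\text{and}\quad\|g(a_j)\cdots g(a_{n-1})\|<B
  \ \text{ at }z=E,\qquad\text{for all }j<n .
\]
The expected size of generation $n$ is finite. So we can fix $B$ such
that for all unit vectors $e\in\RR^2$
\begin{equation}\label{eq-three}
  \EE\sum_{|x|=n}\one\big[\cG_x,\ \|U_x(E)e\|<1/2\big]\ge3 .
\end{equation}

\medskip\noindent\emph{Step 5: the contradiction.}
For $z=E+i\eta$, $\eta>0$, set
\[
  e_v=\frac{(Z_v,1)^{\mathsf T}}{\sqrt{1+|Z_v|^2}},\qquad
  y_v=\frac{\Im Z_v}{1+|Z_v|^2}>0 .
\]
Thus $y_v=J(e_v)$, where $J(u)=\Im(u_1\bar u_2)$. One checks that
$J(g(a)u)=J(u)+|u_2|^2\,\Im a$. As $g(a_j)\cdots g(a_{n-1})e_x$ is a
multiple of $e_{x_j}$, we obtain
\begin{equation}\label{eq-current}
  y_{x_j}\ge y_x\,\|g(a_j)\cdots g(a_{n-1})e_x\|^{-2},\qquad0\le j<n .
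\end{equation}
As $\eta\to0$, the vector $e_x$ converges almost surely to a \emph{real}
unit vector $e_x(E)$, which depends only on $T_x$.

Let $\cB_x$ be the event that $\cG_x$ holds and
$\|U_x(E)e_x(E)\|<1/2$. Let $\cB_x^\eta\subset\cB_x$ be the event that,
in addition, the same strict inequalities for the norms hold at
$z=E+i\eta$. By dominated convergence,
\[
  \epsilon(\eta):=\EE\sum_{|x|=n}\one[\cB_x\setminus\cB_x^\eta]
  \to0\quad\text{as }\eta\to0 .
\]
By \eqref{eq-many} and \eqref{eq-three}, for every $\theta>0$,
\begin{equation}\label{eq-count}
  \EE\sum_{|x|=n}\one[\cB_x^\eta,\ y_x\ge\theta]\ge
  3\,\PP\{y_o\ge\theta\}-\epsilon(\eta).
\end{equation}
On the event in the sum, \eqref{eq-current} gives $y_o>4\theta$ and
$y_{x_j}>\theta/B^2$ for all $j\le n$. At most $B^n$ vertices satisfy
$\cG_x$, so
\begin{equation}\label{eq-amp}
  \PP\{y_o>4\theta\}\ge
  B^{-n}\big(3\,\PP\{y_o\ge\theta\}-\epsilon(\eta)\big).
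\end{equation}

Put $p_0=(nBm^n)^{-1}$, and choose $\theta_0=\theta_0(\eta)>0$ with
\[
  \PP\{y_o>\theta_0\}\le p_0\le\PP\{y_o\ge\theta_0\}.
\]
Applying \eqref{eq-amp} a fixed number of times, we find $p_1>0$,
independent of $\eta$, such that $\PP\{y_o\ge B^2\theta_0\}>p_1$ for all
small $\eta$. Choose $\theta_1=\theta_1(\eta)$ with
\[
  \PP\{y_o>\theta_1\}\le p_1\le\PP\{y_o\ge\theta_1\}.
\]
Then $\theta_1\ge B^2\theta_0$.

Let $\cD_x$ be the event that $\cB_x^\eta$ holds, $y_x\ge\theta_1$, and
$y_w\le\theta_0$ for every side child $w$ of the path. On $\cD_x$ we have
$y_{x_j}>\theta_0$ for all $j\le n$. The events $\cD_x$, $|x|=n$, are
therefore \emph{disjoint}: where two paths separate, the next vertex of
one of them is a side child for the other.

On $\cG_x$ there are at most $nB$ side children. By \eqref{eq-many} and a
union bound, the condition on them lowers the left-hand side of
\eqref{eq-count}, taken at $\theta=\theta_1$, by at most
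\[
  m^n\,nB\,p_0\,\PP\{y_o\ge\theta_1\}=\PP\{y_o\ge\theta_1\}.
\]
Each $\cD_x$ implies $y_o>\theta_1$. Hence
\[
  \PP\{y_o>\theta_1\}\ge\EE\sum_{|x|=n}\one[\cD_x]\ge
  2\,\PP\{y_o\ge\theta_1\}-\epsilon(\eta).
\]
This forces $p_1\le\epsilon(\eta)$, which is false for small $\eta$. We
have proved \eqref{eq-claim}, and with it theorem~\ref{th-res}.\qed

\section{Proof of theorem \ref{th-tr} (transmission estimate)}

\emph{Step 1: the test measures.}
Let $b>0$, and let $f$ be a polynomial which is non-negative on
$[0,\infty)$ and such that
\[
  d\sigma(t)=f(t^2/b)\,\frac{\sqrt{4b-t^2}}{2\pi b}\,dt,\qquad
  |t|\le2\sqrt b,
\]
is a probability measure. Put $L(s)=\int\log|s-t|\,d\sigma(t)$. There is
an even polynomial $Q$ such that
\begin{equation}\label{eq-Q}
  Q(0)=L(0),\qquad s\,\big(Q'(s)-L'(s)\big)\ge0\quad(s\in\RR).
\end{equation}
Indeed, by scaling it suffices to take $b=1$. Then
\[
  \int\frac{d\sigma(t)}{z-t}=Q'(z)-\tfrac12f(z^2)\sqrt{z^2-4},
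\]
where $Q'$ is the polynomial part at infinity of
$\frac12f(z^2)\sqrt{z^2-4}$. The latter function is purely imaginary on
$(-2,2)$, and its product with $z$ is non-negative on the rest of $\RR$.
This gives \eqref{eq-Q}.

The polynomial $Q$ depends linearly on $f$. Write $y=s^2/b$, and let
$C_i=1,1,2,5,14,\dots$ be the Catalan numbers. For $b=1$, the monomial
$f=y^j$ has mass $C_j$ and contributes
\[
  \frac{y^{j+1}}{4j+4}-\sum_{i=0}^{j-1}\frac{C_i\,y^{j-i}}{2(j-i)}+k_j,
  \qquad k_0,\dots,k_4=-\frac12,\ \frac14,\ \frac56,\ \frac{59}{24},\
  \frac{449}{60}.
\]
The constant $k_j$ is half the derivative at $l=j$ of
$\Gamma(2l+1)/(\Gamma(l+1)\Gamma(l+2))$, which is the absolute moment of
order $2l$ of the semicircle law. We need three cases:
\begin{align}
  f&=1:& Q&=\tfrac12\log b+\tfrac14y-\tfrac12,\label{eq-Q1}\\
  f&=y:& Q&=\tfrac12\log b+\tfrac18y^2-\tfrac12y+\tfrac14,\label{eq-Q2}\\
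  f&=\tfrac16y^2(4-y)^2:& Q&=\tfrac12\log b+
  \frac{2y^5-25y^4+100y^3-100y^2-100y+46}{240}.\label{eq-Q3}
\end{align}

\medskip\noindent\emph{Step 2: the sum rule.}
Let $r(z)=z+\int(s-z)^{-1}d\rho(s)$, where $\rho\ge0$ has finite moments
of all orders. Define $\tau_0=1$, and define $\tau_k=\tau_k(r)$ by the
expansion at infinity
\[
  \log\frac{r(z)}z\sim-\sum_{k\ge1}\frac{\tau_k}{k\,z^k}.
\]
The $\tau_k$ are polynomials in the moments of $\rho$, and
$\tau_2=2\rho(\RR)$. We claim that, if $Q(s)=\sum_kq_ks^k$, then
\begin{equation}\label{eq-sum}
  \int\log|r(E)|\,d\sigma(E)\le\sum_kq_k\,\tau_k(r).
\end{equation}

Assume first that $\rho$ has compact support. The function
$\xi(s)=\pi^{-1}\arg r(s+i0)-\one[s<0]$ is bounded and compactly
supported, and $s\,\xi(s)\ge0$. Moreover,
\[
  \log\frac{r(z)}z=\int\frac{\xi(s)\,ds}{s-z},\qquad\text{so that}\qquad
  \tau_k=\int ks^{k-1}\xi(s)\,ds\quad(k\ge1).
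\]
Take real parts on the real axis and integrate against $\sigma$. By
\eqref{eq-Q},
\[
  \int\log|r|\,d\sigma=L(0)+\int L'\xi\,ds\le Q(0)+\int Q'\xi\,ds,
\]
which is \eqref{eq-sum}.

In general, restrict $\rho$ to $[-R,R]$ and let $R\to\infty$. The
$\tau_k$ converge, and the corresponding functions $r^{(R)}$ converge to
$r$ almost everywhere on $\supp\sigma$. The arguments of the $r^{(R)}$
are bounded and $r^{(R)}(i)\to r(i)$. By the $L^2$ bound for conjugate
functions, $\log|r^{(R)}|$ is bounded in $L^2(\sigma)$. So the left-hand
side of \eqref{eq-sum} converges as well.

\medskip\noindent\emph{Step 3: the case of theorem \ref{th2}.}
Take $f=1$ and $b=K$. Keep only the vertices $x$ with
$V_{x_0}=\dots=V_{x_{n-1}}=0$; their expected number is $(Kp)^n$. For
such $x$, \eqref{eq-rj} gives $\tau_2(r_j)\le2K$, whatever the potential
on the side branches. By \eqref{eq-Q1} and \eqref{eq-sum},
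$\int\log|r_j|\,d\sigma\le\frac12\log K$. With \eqref{eq-fact} we obtain
$\Phi(\sigma)\ge\log(p\sqrt K)>0$.

\medskip\noindent\emph{Step 4: a variational bound for the Poisson tree.}
Let $V\equiv0$, and let $N$ be Poisson with mean $c$. The support
condition of theorem~\ref{th-res} then holds for every $b$. Under
$\PP_*$ the numbers of side children are again Poisson with mean $c$. By
\eqref{eq-fact}, \eqref{eq-many}, \eqref{eq-sum} and Jensen's inequality,
for any probability $\PP'$ of finite relative entropy with respect to
$\PP_*$ under which the $\tau_k(r_j)$ are integrable,
\begin{equation}\label{eq-var}
  \log\EE\sum_{|x|=n}e^{-\int\log|D_x|d\sigma}\ge n\log c
  -\mathrm{Ent}(\PP'|\PP_*)-\sum_{j<n}\sum_kq_k\,\EE'\tau_k(r_j).
\end{equation}

To compute the last term put $u=z^{-2}$. For a vertex $v$ of
$T\setminus T_x$, let $G_v$ be $-z$ times the Green function at $v$ of
its subtree in $T\setminus T_x$, and let $S_v$ be the sum of the $G_w$
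over its children there. By \eqref{eq-rec}, as formal series in $u$,
\begin{equation}\label{eq-series}
  G_v^{\,l}=(1-uS_v)^{-l}=\sum_{i\ge0}\binom{i+l-1}{i}u^iS_v^{\,i},
  \qquad
  \sum_{k\ge1}\frac{\tau_{2k}(r_j)}{2k}\,u^k=
  \sum_{i\ge1}\frac{u^iS_{x_j}^{\,i}}{i}.
\end{equation}
Thus $\tau_{2k}(r_j)$ depends only on the first $k$ generations below
$x_j$. For the measures $\PP'$ used below and $k\le5$, its expectation
has a common value $t_{2k}$ for all $j\le n-6$. For the five remaining
$j$ it is bounded uniformly in $n$.

Moments are propagated through \eqref{eq-series} by the following rule:
the $l$-th cumulant of a sum of independent copies of $G$, whose number
is Poisson with mean $\lambda$, equals $\lambda\,\EE G^l$.

\medskip\noindent\emph{Step 5: the case $c\ge3/2$.}
Take $\PP'=\PP_*$. At a path vertex,
$\EE'S=1+c+(1+c+c^2)u+O(u^2)$ and $\EE'S^2=1+3c+c^2+O(u)$. Hence
$t_2=2+2c$ and $t_4=6+10c+6c^2$. With $f=y$ and $b=c+1$, formulas
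\eqref{eq-Q2} and \eqref{eq-var} give
\[
  \Phi(\sigma)\ge\log c-\frac12\log(c+1)+\frac{c}{4(c+1)^2}.
\]
The right-hand side is increasing for $c\ge1$, and it exceeds $0.007$ at
$c=3/2$.

\medskip\noindent\emph{Step 6: the case $1.41\le c\le3/2$.}
Call the distance of a vertex to the path its \emph{depth}. Define $\PP'$
by keeping all offspring numbers independent and Poisson, with the
following means:
\begin{itemize}
\item $5/4$ for the side children of the path vertices, and for the
children of the vertices of depth $1$;
\item $7/5$ for the children of the vertices of depth $2$, $3$ and $4$;
\item $c$ for all deeper vertices.
\end{itemize}
The relative entropy of the Poisson law of mean $\lambda$ with respect to
that of mean $c$ is $h(\lambda,c)=\lambda\log(\lambda/c)-\lambda+c$.
Counting the expected number of vertices of each depth, we find
\begin{equation}\label{eq-ent}
  \frac1n\,\mathrm{Ent}(\PP'|\PP_*)=
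  \Big(1+\frac54\Big)h\Big(\frac54,c\Big)+
  \frac{25}{16}\Big(1+\frac75+\frac{49}{25}\Big)h\Big(\frac75,c\Big).
\end{equation}

We now apply \eqref{eq-series} and the cumulant rule, working towards the
path. Each series is cut at the order needed for $t_{10}$. To that order
it does not depend on $c$, and all the decimals shown are exact. Every
series $\EE'G^l$ starts with $1$. At depth $2$,
\[
  \EE'G=1+1.4u+5.32u^2+26.88u^3,\quad\EE'G^2=1+2.8u+14u^2,\quad
  \EE'G^3=1+4.2u .
\]
At depth $1$,
\begin{align*}
  \EE'G&=1+1.25u+4.5625u^2+22.415625u^3+130.27578125u^4,\\
  \EE'G^2&=1+2.5u+11.9375u^2+68.4875u^3,\\
  \EE'G^3&=1+3.75u+22.125u^2,\qquad\EE'G^4=1+5u .
\end{align*}
For the sum $W$ of the $G_w$ over the side children of a path vertex,
\begin{align*}
  \EE'W&=1.25+1.5625u+5.703125u^2+28.01953125u^3+162.8447265625u^4,\\
  \EE'W^2&=2.8125+7.03125u+31.62109375u^2+173.48046875u^3,\\
  \EE'W^3&=7.890625+29.58984375u+155.537109375u^2,\\
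  \EE'W^4&=26.34765625+131.73828125u,\qquad\EE'W^5=100.9814453125 .
\end{align*}
At a path vertex $S=W+G$, where $G$ belongs to the next path vertex and
is independent of $W$. Solving \eqref{eq-series} order by order, we get
on the path
\begin{align*}
  \EE'G&=1+2.25u+10.125u^2+57.1875u^3+365.90625u^4,\\
  \EE'G^2&=1+4.5u+26.5625u^2+176.8125u^3,\\
  \EE'G^3&=1+6.75u+49.3125u^2,\qquad\EE'G^4=1+9u,
\end{align*}
and
\begin{align*}
  \EE'S&=2.25+3.8125u+15.828125u^2+85.20703125u^3+528.7509765625u^4,\\
  \EE'S^2&=6.3125+20.28125u+101.93359375u^2+606.60546875u^3,\\
  \EE'S^3&=21.078125+97.98046875u+570.416015625u^2,\\
  \EE'S^4&=80.78515625+488.23828125u,\qquad\EE'S^5=347.0009765625 .
\end{align*}
The second identity in \eqref{eq-series} now yields
\[
  t_2=\frac{18}4,\quad t_4=\frac{446}{4^2},\quad t_6=\frac{12670}{4^3},
  \quad t_8=\frac{387134}{4^4},\quad t_{10}=\frac{12427798}{4^5}.
\]

Take $f=\frac16y^2(4-y)^2$ and $b=9/4$, so that $\sigma$ has a density
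proportional to $t^4(9-t^2)^{5/2}$ on $[-3,3]$. Replacing $y^k$ by
$t_{2k}/b^k$ in \eqref{eq-Q3}, we obtain
\begin{align*}
  \sum_kq_kt_k&=\log\frac32+
  \frac{24855596-87105150+102627000-32513400-9093546}{240\cdot9^5}\\
  &=\log\frac32-\frac{61475}{708588},
\end{align*}
where $t_0=1$. By \eqref{eq-var} and \eqref{eq-ent},
\[
  \Phi(\sigma)\ge\phi(c):=\log\frac{2c}3+\frac{61475}{708588}
  -\frac94\,h\Big(\frac54,c\Big)-\frac{109}{16}\,h\Big(\frac75,c\Big).
\]
The function $\phi$ is concave, and $61475/708588>0.08675$. At $c=1.41$,
\[
  \log0.94>-0.06188,\qquad h(5/4,c)<0.00945,\qquad h(7/5,c)<0.00004,
\]
so $\phi(1.41)>0.003$. At $c=3/2$ we have $h(5/4,c)<0.0222$ and
$h(7/5,c)<0.0035$, so $\phi(3/2)>0.01$. Hence $\phi>0$ on the whole
interval. This settles the case of theorem~\ref{th1}(a).

\medskip\noindent\emph{Step 7: binomial offspring.}
Fix $c\ge1.41$ and keep the measure $\sigma$ of step 5 or 6; the support
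condition holds once $K\ge b$. Under $\PP_*$ the number of side children
is binomial with parameters $K-1$ and $c/K$, and \eqref{eq-var} remains
valid. In the definition of $\PP'$, replace each Poisson law of mean
$\lambda$ by the binomial law with success probability $\lambda/K$ and
with $K$ trials, or $K-1$ trials on the path.

The numbers $t_{2k}$, $k\le5$, are polynomials in finitely many moments
of these laws, so they converge to their Poisson values as $K\to\infty$.
So does the relative entropy per path vertex. The lower bound on
$\Phi(\sigma)$ therefore converges to the positive bound found above.
This covers theorem~\ref{th1}(b) and completes the proof of
theorem~\ref{th-tr}.\qed

\end{document}
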